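\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}
\newtheorem{rem}[thm]{Remark}
\newtheorem{propdfn}[thm]{Proposition-Definition}

\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cv}{\overline{cv}}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Stab}{Stab}

\begin{document}

\title[Invariant measures on currents]{Invariant measures on the space of currents on a free group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify, in terms of measured laminations on surfaces, the ergodic $Out(F)$-invariant Radon measures on the space of geodesic currents on a free group $F$ of rank at least three. Each of them is obtained from a discrete orbit by adding laminations on a canonical, possibly empty, surface. In particular, $Out(F)$ has no analogue of the Thurston measure.
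\end{abstract}

\maketitle

\section{Introduction}

A \emph{geodesic current} on a free group $F$ of finite rank $k$ is an $F$-invariant locally finite measure on the set of lines in a Cayley tree of $F$. Currents form a locally compact cone $Curr(F)$, in which weighted conjugacy classes are dense and on which $Out(F)$ acts linearly. Following Bonahon's work on surfaces~\cite{Bo}, Martin~\cite{Ma} and Kapovich~\cite{Ka} developed this action as a tool for studying $Out(F)$. Its model is the action of the mapping class group of a surface $S$ on currents and on the space $ML(S)$ of measured laminations.

A basic feature of the surface theory is the Thurston measure on $ML(S)$. It is invariant, homogeneous under scaling and, for orientable $S$, ergodic~\cite{Mas}. These properties underlie Mirzakhani's count of simple closed geodesics~\cite{Mi}. The ergodic invariant Radon measures on $ML(S)$ were classified by Lindenstrauss and Mirzakhani~\cite{LM} and by Hamenst\"adt~\cite{Ha}. Erlandsson and Mondello~\cite{EM} extended the classification to currents on $S$. Since $Out(F_2)$ is the extended mapping class group of the punctured torus, the case $k=2$ belongs to this theory. For $k\ge 3$ we know of no earlier classification, even for the measures supported on the closure of the weighted primitive classes.

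The purpose of this paper is to obtain such a classification for every $k\ge 3$. Call a nonzero current $\rho$ \emph{discrete} if its $Out(F)$-orbit meets each compact subset of $Curr(F)$ in a finite set. Theorem~\ref{thm:discrete} gives an intrinsic description of these currents. To each of them we attach a canonical compact surface $\Sigma(\rho)$, which may be empty or disconnected. The stabilizer $\Stab(\rho)$ acts on $ML(\Sigma(\rho))\subseteq Curr(F)$ through a subgroup of finite index in the mapping class group. Our main result, Theorem~\ref{thm:main}, says that \emph{the ergodic $Out(F)$-invariant Radon measures on $Curr(F)-\{0\}$ are exactly the measures}
\[
m_{\rho,\theta}=\sum_{\phi\in Out(F)/\Stab(\rho)}\phi_*(\rho+\theta).
\]
Here $\rho$ is discrete, $\theta$ is an ergodic $\Stab(\rho)$-invariant Radon measure on $ML(\Sigma(\rho))$ concentrated on laminations without closed leaves, and $\rho+\theta$ is the translate of $\theta$ by $\rho$. The pair $(\rho,\theta)$ is unique up to the action of $Out(F)$. When $\Sigma(\rho)$ is orientable, $\theta$ is either a point mass at $0$ or a finite sum of Thurston measures of unions of components.

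It is essential that $\rho$ cannot be zero. For instance, if $F=\pi_1(S)$, then the translates of the Thurston measure on $ML(S)$ do not add up to a locally finite measure, but they do once the boundary of $S$ is added to every lamination. More generally, every ergodic invariant Radon measure is singular with respect to its own rescalings. On the closure of the weighted primitive classes, which is the usual substitute for $ML(S)$, invariant Radon measures see only the currents that are disjoint from a free splitting (Corollary~\ref{cor:nothurston}).

The proof has two parts. In Theorem~\ref{thm:tame} we show that, for any invariant Radon measure, Whitehead's cut vertex algorithm terminates on almost every current. If a free splitting is crossed with weight $\varepsilon$, then one can twist along it by any word of length about $1/\varepsilon$ at bounded cost. For $k\ge3$ there are exponentially many such words, so the set of these currents has exponentially small measure. By the Borel--Cantelli lemma the $n$-th step of the algorithm then shortens a typical current by at least $c/n$, and this cannot go on forever. The abundance of twists is familiar from the growth of primitive elements~\cite{PW}; see~\cite{KP} for a related phenomenon.

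In the second part we determine the structure of the currents on which the algorithm terminates. The main step, in Theorem~\ref{thm:dual}, concerns a current whose Whitehead graph is connected and has no cut vertex. If it has zero intersection with an $\mathbb R$-tree, then a definite part of it is carried by point stabilizers, and this forces the tree to be built from surfaces and cyclic splittings. Here we adapt the classical outermost vertex argument for Whitehead graphs~\cite{Wh,St,CM}. We also use the index theorem of Coulbois and Hilion, Rips theory, JSJ decompositions and the shortening argument of Rips and Sela, which are stated where they are needed. The resulting decomposition is a free group counterpart of the decompositions of surface currents in~\cite{BIPP,EM}.

There is one case in which we obtain a reduction rather than an explicit list. The surface $\Sigma(\rho)$ can be non-orientable. Theorem~\ref{thm:main} holds then as well, but we do not classify the invariant measures on the laminations of a non-orientable surface.

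\section{Basic definitions}

\begin{conv}
Throughout, $F$ is a free group of finite rank $k\ge 3$ and $G$ is an arbitrary nontrivial finitely generated free group. A \emph{line} is an unordered pair of distinct points of $\partial G$, and $\cL G$ is the space of lines. We denote by $Curr(G)$ the space of $G$-invariant locally finite positive Borel measures on $\cL G$, with the weak topology. These are the flip-invariant currents of~\cite{Ka}.

For a free basis $A$ of $G$ with Cayley tree $X$, let $\|\mu\|=\|\mu\|_A$ be the sum over $a\in A$ of the measure of the set of lines containing the edge $[1,a]$. The sets $\{\|\mu\|\le L\}$ are compact. An \emph{invariant Radon measure} is an $Out(F)$-invariant Borel measure on $Curr(F)-\{0\}$ that is finite on compact sets. Ergodic measures are assumed to be nonzero.
\end{conv}

We recall some facts from~\cite{Ka}. A nontrivial $g\in G$ defines a counting current $\eta_g$, and $\|\eta_g\|$ is the cyclically reduced length of $g$. The multiples of counting currents are dense in $Curr(G)$. An injective homomorphism $h:H\to G$ of finitely generated free groups induces a continuous linear map $h_*:Curr(H)\to Curr(G)$ with $h_*\eta_g=\eta_{h(g)}$. For an inclusion $\iota$ this map is $\iota_*\nu=\sum_{gH\in G/H}g\nu$, since both sides are continuous and agree on counting currents.

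For nonabelian $G$ let $\cv(G)$ be the closure of the unprojectivized outer space, that is, the space of nontrivial minimal very small actions of $G$ on $\mathbb R$-trees. Write $\ell_T$ for the translation length function of $T$. By~\cite{KL09} the intersection form extends to a continuous map
\[
I:\cv(G)\times Curr(G)\to[0,\infty),\qquad I(T,\eta_g)=\ell_T(g),
\]
which is homogeneous in $T$ and linear in the current.

\begin{defn}[Carrying]
A \emph{family} is a finite collection $\cH$ of nontrivial finitely generated subgroups of $G$. A current is \emph{carried} by $\cH$ if it is concentrated on the closed set $\bigcup_{H\in\cH}G\cdot\cL H$. We say that $G$ is \emph{freely indecomposable relative to $\cH$} if $G$ fixes a point in every simplicial $G$-tree with trivial edge stabilizers in which the members of $\cH$ are elliptic.
\end{defn}

\begin{lem}\label{lem:carry}
Let $\mu\in Curr(G)$.
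\begin{enumerate}
\item If $\cH$ carries $\mu$, then $\mu=\sum_{H\in\cH}\iota_*\nu_H$ with $\nu_H\in Curr(H)$. Hence $\mu$ is fixed by every automorphism that restricts to a conjugation on each member of $\cH$.
\item If $\cH$ and $\cH'$ carry $\mu$, then so does a family of subgroups of the form $H\cap gH'g^{-1}$, with $H\in\cH$ and $H'\in\cH'$.
\item Let $H\le G$ be finitely generated, possibly trivial, and let $\Lambda$ be an $H$-invariant Borel set of lines. Suppose that every line of $\Lambda$ has an end in $\partial H$, or that the sets $g\Lambda$, $gH\in G/H$, are pairwise disjoint. Then $\mu$-almost every line of $\Lambda$ belongs to $\cL H$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), partition the lines into invariant Borel sets to reduce to $\cH=\{H\}$. A line lies in $g\cL H$ for boundedly many cosets $gH$. Divide the restriction of $\mu$ to $\cL H$ by the number of these cosets to obtain $\nu_H$.

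Part (2) holds because $\partial H\cap g\partial H'=\partial(H\cap gH'g^{-1})$, and these intersections are finitely generated and nontrivial for only finitely many double cosets $HgH'$.

For (3), the restriction of $\mu$ to $\Lambda$ defines a shift-invariant measure on the reduced edge-paths indexed by $\mathbb Z$ in $X/H$. This graph is a tree, or a finite core with trees attached. In the first case, the set of paths lying in the core at all times $t\ge0$ has finite measure and is mapped into itself by the shift. So almost all of these paths lie in the core at all times. In the second case, disjointness shows that the total mass is at most the mass of the oriented lines through one vertex of $X$. By Poincar\'e recurrence almost every path is recurrent in both directions, and hence lies in the core.
\end{proof}

\section{Whitehead graphs and tame currents}

\begin{defn}[Whitehead graph]
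Let $A$ be a free basis of $G$ and let $\mu\in Curr(G)$. The \emph{weight} of a pair of distinct letters $x,y\in A^{\pm1}$ is the measure of the set of lines containing both $[1,x]$ and $[1,y]$. The \emph{Whitehead graph} of $\mu$ has vertex set $A^{\pm1}$, and its edges are the pairs of positive weight. For $D\subseteq A^{\pm1}$ let $c_D(\mu)$ be the total weight of the edges joining $D$ to its complement.
\end{defn}

Each subword $xy$ of a cyclic word $g$ contributes $1$ to the weight of $\{x^{-1},y\}$ in $\eta_g$. In general $c_{\{x\}}=c_{\{x^{-1}\}}$, $\|\mu\|=\sum_{a\in A}c_{\{a\}}(\mu)$ and $c_D(\mu)\le\|\mu\|$.

Let $x\in A^{\pm1}$ and $D\subseteq A^{\pm1}-\{x^{\pm1}\}$, and let $1_D$ be the indicator function of $D$. The Whitehead automorphism $\sigma_{D,x}$ fixes $x$ and sends each letter $z\ne x^{\pm1}$ to $x^{1_D(z)}zx^{-1_D(z^{-1})}$. Whitehead's classical formula reads
\begin{equation}\label{eq:wh}
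c_{\{x\}}(\sigma_{D,x}\mu)=c_{D\cup\{x\}}(\mu),\qquad
c_{\{z\}}(\sigma_{D,x}\mu)=c_{\{z\}}(\mu)\quad (z\ne x^{\pm1}).
\end{equation}
It holds for cyclic words by inspection and for all currents by density.

\begin{defn}[Reductions]
A pair $(D,x)$ as above is a \emph{reduction} for $\mu$ if $c_D(\mu)>0$ and every edge leaving $D$ ends at $x$.
\end{defn}

For a reduction we have $c_{D\cup\{x\}}(\mu)=c_{\{x\}}(\mu)-c_D(\mu)$, so that
\begin{equation}\label{eq:red}
\|\sigma_{D,x}\mu\|=\|\mu\|-c_D(\mu).
\end{equation}

\begin{defn}[Tame currents]
A current on $G$ is \emph{$2$-connected} if, for some free basis, its Whitehead graph is connected and has no cut vertex. A current $\mu$ is \emph{tame} if $G=G_0*G_1*\dots*G_s$, where $s\ge1$ and $G_0$ may be trivial, and $\mu=\sum_{i=1}^s\iota_*\mu_i$ with each $\mu_i\in Curr(G_i)$ being $2$-connected. The pairs $(G_i,\mu_i)$, $i\geq 1$, are the \emph{factors} of $\mu$.
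\end{defn}

\begin{lem}\label{lem:nored}
A nonzero current that admits no reduction is tame.
\end{lem}

\begin{proof}
Let $C$ be a component of the Whitehead graph containing an edge. If $x\in C$ and $x^{-1}\notin C$, then $(C-\{x\},x)$ is a reduction. If $x$ is a cut vertex of $C$ and $D$ is a component of $C-\{x\}$ not containing $x^{-1}$, then $(D,x)$ is a reduction. Thus $C=C^{-1}$ and $C$ has no cut vertex. All the letters along a line in the support of the current therefore belong to one such component. The free factors generated by these components give the required decomposition.
\end{proof}

\begin{defn}[Systole]
For a closed-open set $U\subseteq\partial G$ let $C_U$ be the compact open set of lines with exactly one end in $U$. Put $\sys(\mu)=\inf\mu(C_U)$, where $U\ne\varnothing,\partial G$.
\end{defn}

The systole is invariant under $Aut(G)$. It is upper semicontinuous, being an infimum of continuous functions. The next lemma is a weighted form of the argument behind Whitehead's cut vertex lemma. It will be important that one exceptional point is allowed.

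\begin{lem}\label{lem:cut}
Let $G$ be nonabelian and let $\mu\in Curr(G)$ be $2$-connected. There is $\kappa>0$ with the following property. If $V,V'$ are disjoint nonempty open sets covering all but at most one point of $\partial G$, then the lines joining $V$ to $V'$ have measure at least $\kappa$.
\end{lem}

\begin{proof}
Use a basis in which the Whitehead graph is connected and has no cut vertex, and let $\kappa$ be the least weight of an edge. Choose $\xi$ with $\partial G-\{\xi\}\subseteq V\cup V'$. Orient the edges of $X$ away from $\xi$, and let $U(e)$ be the set of ends beyond the edge $e$. Call $e$ \emph{mixed} if $U(e)$ meets both $V$ and $V'$.

Any two points different from $\xi$ lie in a common $U(e)$, so there is a mixed edge. By compactness of $U(e)$, only finitely many mixed edges lie beyond it. Hence there is a mixed edge none of whose immediate successors is mixed. These successors correspond to all the vertices of the Whitehead graph but one. Each of them leads entirely into $V$ or entirely into $V'$, and both kinds occur. As there is no cut vertex, two successors of different kinds are joined by an edge of the Whitehead graph. The lines containing both of them join $V$ to $V'$ and have measure at least $\kappa$.
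\end{proof}

\begin{cor}\label{cor:sys}
We have:
\begin{enumerate}
\item A current $\mu\in Curr(G)$ is $2$-connected if and only if $\sys(\mu)>0$.
\item In that case $G$ is freely indecomposable relative to every family carrying $\mu$.
\item The factors of a tame current are unique up to order and conjugacy.
\end{enumerate}
\end{cor}

\begin{proof}
Part (1) is obvious for cyclic $G$. Otherwise the ``only if'' direction follows from Lemma~\ref{lem:cut}. Conversely, $c_D(\phi\mu)\ge\sys(\mu)$ for every automorphism $\phi$ and every nonempty proper subset $D$. If $\sys(\mu)>0$, then all these Whitehead graphs are connected, and by~\eqref{eq:red} any sequence of reductions terminates. The last graph has no cut vertex.

For (2), an edge of a nontrivial minimal $G$-tree with trivial edge stabilizers divides $\partial G$ into two nonempty closed-open sets. The boundary of each vertex stabilizer lies in one of them. So a current carried by elliptic subgroups has systole zero.

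For (3), let $(G_i,\mu_i)$ and $(G'_j,\mu'_j)$ be two systems of factors. Take a $G$-tree with trivial edge stabilizers whose nontrivial vertex stabilizers are the conjugates of the $G'_j$. As in Lemma~\ref{lem:carry}(2), $\mu_i$ is carried by elliptic subgroups of $G_i$. By (2), $G_i$ is conjugate into some $G'_j$. The statement follows by symmetry and malnormality of free factor systems.
\end{proof}

\section{Twists and invariant measures}

\begin{conv}
Fix a free basis $A$ of $F$. Call $D\subseteq A^{\pm1}$ \emph{small} if it is disjoint from $\{a^{\pm1},b^{\pm1}\}$ for some distinct $a,b\in A$. Given such $D,a,b$ and $u\in F(a,b)$, let $\tau_u$ be the automorphism that fixes $a,b$ and sends every letter $z\notin\{a^{\pm1},b^{\pm1}\}$ to $u^{1_D(z)}zu^{-1_D(z^{-1})}$. Note that $\tau_u^{-1}=\tau_{u^{-1}}$. For $L,\varepsilon>0$ and an integer $N\ge1$ put
\[
M=M(L,\varepsilon,N)=4(2N+1)\,3^{4L/\varepsilon}.
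\]
\end{conv}

\begin{lem}\label{lem:twist}
Let $D$ be small and let $\nu\in Curr(F)$.
\begin{enumerate}
\item We have $c_D(\tau_u\nu)=c_D(\nu)$ and $\|\tau_u\nu\|\le\|\nu\|+|u|\,c_D(\nu)$.
\item If $c_D(\nu)>\varepsilon$, then at most $M$ elements $u\in F(a,b)$ satisfy both $|u|\le N$ and $\|\tau_u\nu\|<L$.
\end{enumerate}
\end{lem}

\begin{proof}
By density, and since the inequalities on $\nu$ in (2) are strict, we may assume that $\nu=t\eta_g$. The case where $g$ is conjugate into $F(a,b)$ is trivial. Otherwise write the reduced cyclic word $g$ as $z_1h_1\cdots z_rh_r$, where the $z_i$ are letters other than $a^{\pm1},b^{\pm1}$ and the $h_i\in F(a,b)$ may be trivial. Put $p_i=1_D(z_i^{-1})$ and $q_i=1_D(z_{i+1})$.

The automorphism $\tau_u$ replaces $h_i$ by $u^{-p_i}h_iu^{q_i}$. No $z_i$ is cancelled, since $z_{i+1}=z_i^{-1}$ implies $p_i=q_i$ and $h_i\ne1$. The index $i$ contributes $1$ to $c_D(\eta_g)$ if $p_i\ne q_i$, it contributes $2$ if $p_i=q_i=1$ and $h_i\ne1$, and otherwise it contributes $0$. In the last case $h_i$ is unchanged. This proves (1).

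Call $i$ \emph{active} if its contribution is positive, and let $P$ be the number of active indices. Then $2tP>\varepsilon$. For active $i$ there is a subset $Z_i$ of the Cayley tree of $F(a,b)$, independent of $u$, with
\[
|u^{-p_i}h_iu^{q_i}|\ge d(u,Z_i).
\]
Namely, $Z_i$ is one of the points $h_i^{\pm1}$ if $p_i\ne q_i$, and it is the axis of $h_i$ otherwise. If $\|\tau_u\nu\|<L$, then the sum of the distances $d(u,Z_i)$ is less than $L/t<2LP/\varepsilon$. So $d(u,Z_i)\le4L/\varepsilon$ for at least $P/2$ active indices.

The ball of radius $N$ projects to at most $2N+1$ vertices of $Z_i$, and a ball of radius $R$ has at most $2\cdot3^R$ vertices. Thus, for each $i$, at most $M/2$ elements $u$ with $|u|\le N$ lie within distance $4L/\varepsilon$ of $Z_i$. Counting the pairs $(u,i)$ gives (2).
\end{proof}

\begin{prop}\label{prop:cusp}
Let $m$ be an invariant Radon measure, let $D$ be small, and put
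\[
Y(D,L,\varepsilon)=\{\nu:\ \|\nu\|<L,\ \varepsilon<c_D(\nu)\le2\varepsilon\}.
\]
Then for every $N\geq 1$
\[
(3^N-M)\,m(Y(D,L,\varepsilon))\le M\,m(\{L\le\|\nu\|\le L+2\varepsilon N\}).
\]
\end{prop}

\begin{proof}
Denote the two sets by $Y$ and $K$. Both have finite measure. By invariance,
\[
\sum_{|u|\le N}m(Y\cap\tau_u^{-1}K)=\sum_{|u|\le N}m(\tau_uY\cap K).
\]
There are at least $3^N$ terms. By Lemma~\ref{lem:twist}, a point of $Y$ belongs to $\tau_u^{-1}K$ for all but at most $M$ of them. If $\nu\in\tau_uY$, then $c_D(\nu)>\varepsilon$ and $\|\tau_{u^{-1}}\nu\|<L$. So a point of $K$ belongs to at most $M$ of the sets $\tau_uY$.
\end{proof}

\begin{thm}\label{thm:tame}
Let $m$ be an invariant Radon measure. Then $m$-almost every current is tame.
\end{thm}

\begin{proof}
Fix a finite generating set of $Out(F)$ containing all the $\sigma_{D,x}$, and denote word length by $|\phi|$. Choose $\beta>0$ so that for every $R\geq 0$ the ball of radius $\beta R$ has at most $2^{R/2}$ elements.

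Fix an integer $L\ge1$. Apply Proposition~\ref{prop:cusp} with $\varepsilon=2^{-j}$ and $N=5L\,2^j$. The set on the right is $\{L\le\|\nu\|\le11L\}$, independently of $j$, and $M/3^N=4(2N+1)3^{-L2^j}$. Hence
\[
m(Y(D,L,2^{-j}))\le2^{-2^j}
\]
for all small $D$ and all large $j$. Let $E_j$ be the union of the sets $\phi^{-1}Y(D,L,2^{-j})$ over all small $D$ and all $\phi$ with $|\phi|\le\beta2^j$. For large $j$ we have $m(E_j)\le4^k\,2^{-2^{j-1}}$. By the Borel--Cantelli lemma almost every $\mu$ lies in only finitely many $E_j$. Therefore, for almost every $\mu$ and every $L$, there is $\delta=\delta(\mu,L)>0$ such that
\begin{equation}\label{eq:dioph}
c_D(\phi\mu)\ge\frac{\delta}{1+|\phi|}
\quad\text{if $D$ is small, $\|\phi\mu\|<L$ and $c_D(\phi\mu)>0$.}
\end{equation}

Suppose that such a current $\mu$ is not tame, and take $L>2\|\mu\|$. By Lemma~\ref{lem:nored} there is an infinite sequence of reductions $\mu_0=\mu$, $\mu_{n+1}=\sigma_{D_n,x_n}\mu_n$. Put $\varepsilon_n=c_{D_n}(\mu_n)>0$. By~\eqref{eq:red} we have $\sum\varepsilon_n\le\|\mu\|$.

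If $D_n=D_n^{-1}$, then either $D_n$ or its complement is small, because $k\ge3$. Both sets have the same cut weight $\varepsilon_n$. If $D_n\ne D_n^{-1}$, choose $y\in D_n$ with $y^{-1}\notin D_n$ and put $\mu_n'=\sigma_{D_n-\{y\},y}\,\mu_n$. By~\eqref{eq:wh} we have $c_{\{y\}}(\mu'_n)=\varepsilon_n$ and $\|\mu_n'\|\le2\|\mu\|$. The set $\{y\}$ is small, again because $k\ge3$. In both cases~\eqref{eq:dioph} gives $\varepsilon_n\ge\delta/(n+2)$. This contradicts the convergence of $\sum\varepsilon_n$.
\end{proof}

\section{Currents and surfaces}

\begin{conv}
For a compact surface $\Sigma$ whose components have negative Euler characteristic, $ML(\Sigma)$ is the space of measured laminations in the interior of $\Sigma$, including $0$. Let $ML_0(\Sigma)$ consist of the laminations without closed leaves, again including $0$. We write $Mod(\Sigma)$ for the group of mapping classes fixing the boundary pointwise, and $i$ for Bonahon's intersection number. A lamination on a connected surface is \emph{arational} if it is minimal and its complementary regions are ideal polygons and crowns around boundary components.
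\end{conv}

We use two standard facts about an arational $\lambda\in ML(\Sigma)$, neither of which requires orientability.
\begin{enumerate}
\item[(S1)] A current $\nu$ on $\pi_1(\Sigma)$ with $i(\lambda,\nu)=0$ is the sum of weighted boundary curves and of a measured lamination, possibly zero, supported on $\supp\lambda$.
\item[(S2)] There are $f_n\in Mod(\Sigma)$ with $f_n\lambda\to0$.
\end{enumerate}
Indeed, the geodesics that do not cross $\lambda$, other than its leaves and the boundary curves, are non-recurrent. This gives (S1). First return maps to shorter and shorter transversals give filling train tracks of bounded complexity that carry $\lambda$ with weights tending to zero. There are finitely many such tracks modulo $Mod(\Sigma)$, which gives (S2).

\begin{defn}[Surfaces in a free group]
Let $\Sigma$ be a compact surface, possibly empty, disconnected or non-orientable, each component of which admits an arational lamination. We make it a \emph{surface in $G$} by identifying $G$ with the fundamental group of a finite bipartite graph of groups of the following form. The vertices of the first kind are the components of $\Sigma$ and the edges are its boundary circles, with their fundamental groups and the natural inclusions. The groups at the vertices of the second kind are called \emph{complementary groups}. They are allowed to be equal to edge groups.

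A current is \emph{disjoint from $\Sigma$} if it is carried by the complementary groups. A surface $\Sigma$ in $G$ \emph{contains} a surface $\Sigma'$ in $G$ if there is an embedding $\Sigma'\to\Sigma$ that induces, up to conjugacy, the given inclusion into $G$ of the fundamental group of each component.
\end{defn}

Complementary groups are nontrivial and finitely generated, so $|\chi(\Sigma)|\le\operatorname{rank}(G)-1$. An element of $Mod(\Sigma)$ extends to an automorphism of $G$ that is a conjugation on each complementary group. It therefore fixes every current disjoint from $\Sigma$.

In the Bass--Serre tree, two distinct vertex stabilizers intersect inside an edge stabilizer. Hence a leaf of a lamination on $\Sigma$ belongs to $\cL H$ for exactly one vertex stabilizer $H$. In particular the continuous map $ML(\Sigma)\to Curr(G)$ is injective. It is homogeneous, hence proper, and we regard $ML(\Sigma)$ as a closed subset of $Curr(G)$.

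We need the following part of the theory of relative cyclic JSJ decompositions; see~\cite{RS97} and~\cite[Sections 5 and 6]{GL}. The surface $\Sigma_\cH$ consists of those quadratically hanging vertices of the decomposition that admit arational laminations.

\begin{prop}\label{prop:jsj}
Let $G$ be nonabelian and freely indecomposable relative to a family $\cH$. Consider the surfaces in $G$ for which every member of $\cH$ is conjugate into a complementary group. One of them, denoted $\Sigma_\cH$, contains all the others.
\end{prop}

\begin{propdfn}[The surface of a current]\label{prop:surface}
Let $\rho\in Curr(G)$ be $2$-connected. There is a surface $\Sigma(\rho)$ in $G$ that is disjoint from $\rho$ and contains every surface disjoint from $\rho$. It is unique up to a homeomorphism compatible with the inclusions into $G$. Consequently the stabilizer of $\rho$ acts on $ML(\Sigma(\rho))$ by mapping classes, and every element of $Mod(\Sigma(\rho))$ arises in this way.

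For a tame current $\rho$ with factors $(G_i,\rho_i)$ we put $\Sigma(\rho)=\bigsqcup_i\Sigma(\rho_i)$.
\end{propdfn}

\begin{proof}
For cyclic $G$ the surface is empty. Otherwise $\Sigma_\cH$ is defined for every family $\cH$ carrying $\rho$, by Corollary~\ref{cor:sys}. Choose $\cH$ so that $|\chi(\Sigma_\cH)|$ is maximal and, subject to this, the number of boundary circles is minimal.

Let $\Sigma'$ be disjoint from $\rho$. Intersecting $\cH$ with the complementary groups of $\Sigma'$ as in Lemma~\ref{lem:carry}(2), we obtain a family $\cH'$ carrying $\rho$. Then $\Sigma_{\cH'}$ contains both $\Sigma'$ and $\Sigma_\cH$. By maximality of $|\chi|$, the complement of $\Sigma_\cH$ in $\Sigma_{\cH'}$ consists of annuli and M\"obius bands. By minimality of the number of boundary circles, it consists of collars. So the embedding of $\Sigma_\cH$ is isotopic to a homeomorphism, and $\Sigma_\cH$ contains $\Sigma'$. The same comparison, applied to two surfaces containing each other, gives uniqueness.
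\end{proof}

By Corollary~\ref{cor:sys}(3), for tame $\rho\in Curr(F)$ the space $ML(\Sigma(\rho))$ is a well-defined closed subset of $Curr(F)$, and $\phi ML(\Sigma(\rho))=ML(\Sigma(\phi\rho))$ for $\phi\in Out(F)$.

\begin{defn}[Surface components]
A \emph{surface component} of a $2$-connected current $\mu\in Curr(G)$ is an arational lamination $\lambda$ on a connected surface $\Sigma$ in $G$ such that $\mu-\lambda$ is a current disjoint from $\Sigma$. The surface components of a tame current are those of its factors.
\end{defn}

The support of a surface component $\lambda$ is a minimal closed invariant set of lines, none of which is carried by a complementary group. Thus $\lambda$ is the restriction of $\mu$ to $\supp\lambda$.

\begin{prop}\label{prop:decomp}
Every tame current $\mu$ can be written uniquely as $\mu=\rho+\lambda$, where $\rho$ is tame and has no surface components, and $\lambda\in ML_0(\Sigma(\rho))$.
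\end{prop}

\begin{proof}
Adding a current to a $2$-connected current gives a $2$-connected current. So in any such decomposition $\mu$ and $\rho$ have the same free factors $G_i$. We may therefore assume that $\mu$ is a $2$-connected current on a nonabelian group $G$.

If $\lambda_1$ is a surface component of $\mu$, then $\mu-\lambda_1$ lies in the closure of the orbit of $\mu$, by (S2). By upper semicontinuity $\sys(\mu-\lambda_1)\ge\sys(\mu)$, so $\mu-\lambda_1$ is $2$-connected. Continue in this way for as long as possible: let $\lambda_r$ be a surface component of $\mu^{r-1}=\mu-\lambda_1-\dots-\lambda_{r-1}$, on a surface $\Sigma_r$.

For $p\le r$ the current $\mu^r\le\mu^p$ is disjoint from $\Sigma_p$. Hence $\lambda_p\in ML_0(\Sigma(\mu^r))$. For $p<q\le r$ the current $\lambda_q\le\mu^p$ is also disjoint from $\Sigma_p$, so its support differs from that of $\lambda_p$. Take $f_n\in Mod(\Sigma_p)$ with $f_n\lambda_p\to0$. These automorphisms fix $\lambda_q$ and $\mu^r$. By Proposition~\ref{prop:surface} they preserve the intersection number on $ML(\Sigma(\mu^r))$, and so
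\[
i(\lambda_p,\lambda_q)=i(f_n\lambda_p,\lambda_q)\longrightarrow0.
\]
Thus $\lambda_1+\dots+\lambda_r$ belongs to $ML_0(\Sigma(\mu^r))$ and has $r$ minimal components. These fill disjoint subsurfaces of negative Euler characteristic, so $r<\operatorname{rank}(G)$. The process terminates, and this proves existence.

Suppose that $\mu=\rho+\lambda=\rho'+\lambda'$. Every minimal component of $\lambda$ or $\lambda'$ is a surface component of $\mu$, on the subsurface that it fills. Let $\lambda_1'$ be a minimal component of $\lambda'$. If its support were disjoint from that of $\lambda$, we would have $\lambda'_1\le\rho\le\mu$, and $\lambda_1'$ would be a surface component of $\rho$. So $\lambda_1'$ has the same support as a minimal component of $\lambda$. The two are equal, since each is the restriction of $\mu$ to this support. By symmetry $\lambda=\lambda'$.
\end{proof}

\section{Trees dual to a $2$-connected current}

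In this section $G$ is nonabelian. For an $\mathbb R$-tree $T$ let $\overline T$ be its metric completion and put $\widehat T=\overline T\cup\partial T$. A \emph{direction} at $y\in T$ is a component of $\widehat T-\{y\}$. We first list the known results that we use.

\begin{prop}\label{prop:trees}
Let $T\in\cv(G)$.
\begin{enumerate}
\item \textup{\cite{Le,GaL}} We have $\ell_T=\ell_{T'}+\ell_{T''}$, where $T'$ is a cocompact simplicial metric tree with trivial or cyclic edge stabilizers and $T''\in\cv(G)$ has dense orbits, except that one of the two trees may be a point.
\end{enumerate}
If $T$ has dense orbits, then the following hold.
\begin{enumerate}
\setcounter{enumi}{1}
\item \textup{\cite{GaL,LL}} Arc stabilizers are trivial. The nontrivial stabilizers of points of $\overline T$ fix points of $T$, are finitely generated, and form finitely many conjugacy classes.
\item \textup{\cite{LL,CHL1,CHL2,KL10}} There is an equivariant map $Q:\partial G\to\widehat T$ such that the preimage of every direction is open. If $I(T,\mu)=0$, then the two ends of each line $l\in\supp\mu$ have the same image $Q(l)\in\overline T$, and $l\mapsto Q(l)$ is continuous for the metric topology.
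\item \textup{\cite{CH}} For all but countably many $y\in T$ the set $Q^{-1}(y)$ has at most two elements.
\item \textup{\cite[Theorem 5.1]{Gui}} Suppose that $G$ is freely indecomposable relative to the point stabilizers. Then there are finitely many orbits of closed subtrees $Y\subseteq T$ such that distinct subtrees share at most one point and every arc is covered by finitely many of them. The stabilizer of each $Y$ is the fundamental group of a compact surface, and $Y$ is dual to an arational measured lamination on it.
\end{enumerate}
\end{prop}

Part (4) is a consequence of the finiteness of the $Q$-index. In (5) the other alternatives of Guirardel's theorem do not occur. Splittings over arc or tripod stabilizers would be free, simplicial pieces are excluded by dense orbits, and an axial piece would give $\mathbb Z^2\le G$.

For a segment $\alpha$ in a simplicial $G$-tree and for $g\in G$, let $n_\alpha(g)$ be the number of $\langle g\rangle$-orbits of translates of $\alpha$ contained in the axis of $g$. Put $n_\alpha(g)=0$ if $g$ is elliptic.

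\begin{lem}\label{lem:split}
Let $B$ be a cocompact simplicial $G$-tree with trivial or cyclic edge stabilizers, and let $T\in\cv(G)$. Suppose that every bi-infinite geodesic in $B$ contains a nondegenerate edge-path $\alpha$ such that $\ell_T\ge c\,n_\alpha$ for some $c>0$. Then every current $\mu$ with $I(T,\mu)=0$ is carried by the vertex groups of $B$.
\end{lem}

\begin{proof}
We use the description of $\partial G$ for a splitting over quasiconvex subgroups~\cite[Section 1]{Bow}. The points that do not lie in the boundary of a vertex stabilizer correspond bijectively to the ends of $B$. The two sides of an edge $e$ divide $\partial G-\partial\Stab(e)$ into two open sets.

Suppose that $\mu$ is not carried by the vertex groups. By Lemma~\ref{lem:carry}(3), some line $l\in\supp\mu$ joins two ends of $B$. Choose $\alpha$ and $c$ for the geodesic between them. The setwise stabilizer of $\alpha$ is trivial or cyclic, and its boundary contains neither end of $l$. So $l$ has a compact open neighborhood $C$ that is disjoint from its translates by nontrivial elements of $\Stab(\alpha)$. Shrinking $C$, we may also assume that any element whose pair of fixed points lies in $C$ is hyperbolic in $B$, with axis containing $\alpha$.

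Now $\eta_g(C)$ counts the cosets $f\langle g\rangle$ with $f\{g^{\infty},g^{-\infty}\}\in C$. Such a coset determines the orbit $\langle g\rangle f^{-1}\alpha$ in the axis of $g$. By the choice of $C$, distinct cosets determine distinct orbits. Therefore $\ell_T(g)\ge c\,\eta_g(C)$ for all $g\ne1$. By density $I(T,\mu)\ge c\,\mu(C)>0$, a contradiction.
\end{proof}

\begin{thm}\label{thm:dual}
Let $\mu\in Curr(G)$ be $2$-connected and without surface components. If $T\in\cv(G)$ and $I(T,\mu)=0$, then $\mu$ is carried by a family of subgroups that are elliptic in $T$.
\end{thm}

\begin{proof}
Write $\ell_T=\ell_{T'}+\ell_{T''}$ as in Proposition~\ref{prop:trees}(1). By Lemma~\ref{lem:split}, with $\alpha$ an edge, $\mu$ is carried by the vertex groups of $T'$. If $T''$ is not a point, then $I(T'',\mu)=0$. A finitely generated subgroup that is elliptic in $T'$ and $T''$ is elliptic in $T$. By Lemma~\ref{lem:carry}(2) we may thus assume that $T$ has dense orbits. Let $\cH$ be a family representing the nontrivial point stabilizers, and let $\kappa$ be as in Lemma~\ref{lem:cut}.

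\smallskip
\emph{Step 1. For each closed-open $U\ne\varnothing,\partial G$, the image $\omega$ of $\mu|_{C_U}$ under $Q$ has an atom of mass at least $\kappa$.}

The measure $\omega$ has mass at least $\kappa$ and is concentrated on the compact set $K=Q(C_U\cap\supp\mu)\subseteq\overline T$. We may assume that $K$ is not a point. Choose $x,x'\in K$ at maximal distance. Let $y$ be an interior point of $[x,x']$ with $|Q^{-1}(y)|\le2$, and let $\Delta$ be the direction at $y$ containing $x$. For $z\in\Delta\cap K$ we have
\[
d(x',y)+d(y,z)=d(x',z)\le d(x',x).
\]
Hence $d(y,z)\le d(y,x)$, and $\Delta\cap K$ lies within distance $2d(x,y)$ of $x$.

Replacing $U$ by its complement does not change $C_U$. So we may assume that $U$ contains at most one point of $Q^{-1}(y)$. Put
\[
V=U\cap Q^{-1}(\Delta),\qquad
V'=(\partial G-U)\cup Q^{-1}\big(\widehat T-(\Delta\cup\{y\})\big).
\]
These sets are open and disjoint, and they cover all but at most one point of $\partial G$. Clearly $V'\ne\varnothing$, and $V\ne\varnothing$ because $x\in K$. If a line of $\supp\mu$ joins $V$ to $V'$, then both its ends map into $\Delta$. Its end in $V'$ therefore lies outside $U$, and the line belongs to $C_U$. Lemma~\ref{lem:cut} gives $\omega(\Delta)\ge\kappa$. By Proposition~\ref{prop:trees}(4) we can let $y$ tend to $x$, and we obtain $\omega(\{x\})\ge\kappa$.

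\smallskip
\emph{Step 2. The group $G$ is freely indecomposable relative to $\cH$.}

For $x\in\overline T$ put $\Lambda_x=\{l\in\supp\mu: Q(l)=x\}$. These sets are pairwise disjoint and $g\Lambda_x=\Lambda_{gx}$. By Lemma~\ref{lem:carry}(3), almost every line of $\Lambda_x$ belongs to $\cL\Stab(x)$. Let $\mu'$ be the restriction of $\mu$ to $\bigcup_{H\in\cH}G\cdot\cL H$. By Step 1 we have $\mu'(C_U)\ge\kappa$ for every $U$. Thus $\sys(\mu')>0$, and Corollary~\ref{cor:sys} applies.

\smallskip
\emph{Step 3. The current $\mu$ is carried by $\cH$.}

By Step 2, $T$ is covered by surface trees $Y$ as in Proposition~\ref{prop:trees}(5). Let $B$ be the bipartite tree of this covering. Its vertices are the subtrees $Y$, together with the points $x$ that lie in two subtrees or are fixed by a boundary subgroup of one of the surfaces. We join $x$ to $Y$ when $x\in Y$.

The stabilizer of an edge $(x,Y)$ is either trivial or a boundary subgroup of $\Stab(Y)$. Suppose that it is trivial. Then $x$ lies in a second subtree $Y'$. Collapsing all the other orbits of edges gives a tree with trivial edge stabilizers in which the members of $\cH$ are elliptic. It has no global fixed point, since $\Stab(Y)$ and $\Stab(Y')$ fix different vertices. This contradicts Step 2. So the edges at $Y$ correspond exactly to the boundary subgroups of $\Stab(Y)$. That is, $B$ defines a surface $\Sigma_1\sqcup\dots\sqcup\Sigma_r$ in $G$ whose complementary groups are point stabilizers of $T$.

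Every bi-infinite geodesic in $B$ contains a path $\alpha=(x,Y,x')$. Translation length in $T$ is the sum of the distances $d(x,x')$ over such paths in a period of the axis in $B$. Thus $\ell_T\ge d(x,x')\,n_\alpha$. By Lemmas~\ref{lem:split} and~\ref{lem:carry}(1),
\[
\mu=\mu''+\sum_{j=1}^r\iota_*\nu_j,\qquad \nu_j\in Curr(\pi_1(\Sigma_j)),
\]
where $\mu''$ is carried by $\cH$. Let $\lambda_j$ be the lamination on $\Sigma_j$ dual to the corresponding subtree. On $\pi_1(\Sigma_j)$ we have $\ell_T=i(\lambda_j,\cdot)$, so by continuity $i(\lambda_j,\nu_j)=I(T,\iota_*\nu_j)=0$. By (S1), $\nu_j$ is a sum of boundary curves and of a lamination supported on $\supp\lambda_j$. If this lamination were nonzero, it would be a surface component of $\mu$. Boundary curves are carried by $\cH$, and so $\mu$ is carried by $\cH$.
\end{proof}

\section{Discrete currents}

Recall that a nonzero $\rho\in Curr(F)$ is \emph{discrete} if for every $L$ its orbit contains only finitely many currents of norm at most $L$.

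Fix a free basis $S$ of a nonabelian free group $G$. For a homomorphism $h:G\to F$ put $|h|=\min_{f\in F}\sum_{s\in S}|fh(s)f^{-1}|_A$. If $h_n$ are injective and $|h_n|\to\infty$, then a subsequence of the length functions $g\mapsto\|\eta_{h_n(g)}\|/|h_n|$ converges to $\ell_T$ for some $T\in\cv(G)$. We use the shortening argument of Rips and Sela in the following relative form.

\begin{prop}[\cite{RS94}; see also {\cite[Section 4]{WR}}]\label{prop:short}
Let $h_n$ converge to $T$ as above. Suppose that $G$ is freely indecomposable relative to a family $\cH$ of subgroups elliptic in $T$. Then for some $n$ there is $\alpha\in Aut(G)$ that restricts to a conjugation on each member of $\cH$ and satisfies $|h_n\alpha|<|h_n|$.
\end{prop}

The relative hypothesis enters this argument through~\cite[Theorem 5.1]{Gui}, which decomposes $T$ into surface pieces and simplicial edges with nontrivial stabilizers. The shortening automorphisms are mapping classes of these surfaces and Dehn twists in these edges. They restrict to conjugations on all point stabilizers.

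\begin{thm}\label{thm:discrete}
A current on $F$ is discrete if and only if it is tame and has no surface components.
\end{thm}

\begin{proof}
Let $\rho$ be discrete. By~\eqref{eq:red} every sequence of reductions terminates, so $\rho$ is tame. If $\lambda$ were a surface component, then (S2) would give infinitely many currents $\rho-\lambda+f_n\lambda$ of bounded norm in the orbit. Here automorphisms of one free factor are extended by the identity on the others.

For the converse it suffices to treat each factor separately. So let $\rho\in Curr(G)$ be $2$-connected and without surface components. We show that the currents $h_*\rho$, where $h:G\to F$ is injective, include only finitely many of norm at most $L$. This is clear if $G$ is cyclic.

Let $G$ be nonabelian, and suppose that the currents $(h_n)_*\rho$ are pairwise distinct and have norm at most $L$. Precomposing with automorphisms that fix $\rho$, we may assume that $|h_n|\le|h_n\alpha|$ whenever $\alpha\rho=\rho$. The $h_n$ are pairwise non-conjugate, so $|h_n|\to\infty$. Pass to a subsequence converging to $T\in\cv(G)$. By continuity of the intersection form,
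\[
I(T,\rho)=\lim_{n\to\infty}\frac{\|(h_n)_*\rho\|}{|h_n|}=0.
\]
By Theorem~\ref{thm:dual}, $\rho$ is carried by a family $\cH$ of subgroups elliptic in $T$. By Corollary~\ref{cor:sys}, $G$ is freely indecomposable relative to $\cH$. The automorphism $\alpha$ given by Proposition~\ref{prop:short} fixes $\rho$, by Lemma~\ref{lem:carry}(1). This contradicts the choice of $h_n$.
\end{proof}

\section{Classification of invariant measures}

\begin{defn}[Induced measures]
An \emph{admissible pair} $(\rho,\theta)$ consists of a discrete current $\rho\in Curr(F)$ and an ergodic $\Stab(\rho)$-invariant Radon measure $\theta$ on $ML(\Sigma(\rho))$ that is concentrated on $ML_0(\Sigma(\rho))$. Let $\rho+\theta$ be the image of $\theta$ under $\lambda\mapsto\rho+\lambda$, and put
\[
m_{\rho,\theta}=\sum_{\phi\in Out(F)/\Stab(\rho)}\phi_*(\rho+\theta).
\]
\end{defn}

\begin{thm}\label{thm:main}
Let $F$ be a free group of finite rank $k\ge3$. The map $(\rho,\theta)\mapsto m_{\rho,\theta}$ induces a bijection from the set of $Out(F)$-orbits of admissible pairs to the set of ergodic $Out(F)$-invariant Radon measures on $Curr(F)-\{0\}$.
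\end{thm}

\begin{proof}
For a discrete current $\rho$ put $Z_\rho=\rho+ML_0(\Sigma(\rho))$. By Proposition~\ref{prop:decomp} and Theorem~\ref{thm:discrete} these sets partition the set of tame currents. Moreover $\phi Z_\rho=Z_{\phi\rho}$.

Let $(\rho,\theta)$ be admissible. The set $\{\|\mu\|\le L\}$ meets $Z_{\phi\rho}$ only if $\|\phi\rho\|\le L$. This happens for finitely many cosets $\phi\Stab(\rho)$. For each of them the set of $\lambda\in ML(\Sigma(\rho))$ with $\|\phi(\rho+\lambda)\|\le L$ is compact. So $m_{\rho,\theta}$ is an invariant Radon measure. An invariant Borel set meets $Z_\rho$ in a $\Stab(\rho)$-invariant set, so $m_{\rho,\theta}$ is ergodic. Since the sets $Z_\rho$ are disjoint, the measure determines the pair up to the action of $Out(F)$.

Conversely, let $m$ be an ergodic invariant Radon measure. By Theorem~\ref{thm:tame}, almost every $\mu$ lies in $Z_{\rho(\mu)}$ for a unique discrete current $\rho(\mu)$. We check that the equivariant map $\mu\mapsto\rho(\mu)$ is Borel. Discreteness is a Borel condition, since $Out(F)$ is countable. For discrete $\rho$ we have $\lambda\in ML_0(\Sigma(\rho))$ if and only if there are factors $(G_i,\rho_i)$ of $\rho$ and surfaces $\Sigma_i$ in $G_i$, disjoint from $\rho_i$, with $\lambda\in ML_0(\bigsqcup\Sigma_i)$. There are countably many choices of free factors and surfaces, and each choice gives a Borel condition on $(\rho,\lambda)$. So these pairs form a Borel set. Addition is continuous and injective on this set, and its inverse is Borel by the Lusin--Souslin theorem.

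For each set $O$ in a countable base of the topology of $Curr(F)$, the set of $\mu$ such that the orbit of $\rho(\mu)$ meets $O$ is invariant. Hence it is null or conull. It follows that the closure of the orbit of $\rho(\mu)$ is almost everywhere constant. Orbits of discrete currents are closed. Thus $m$ is concentrated on $\bigcup_\phi Z_{\phi\rho}$ for a single discrete current $\rho$.

Define $\theta$ by $m|_{Z_\rho}=\rho+\theta$. The map $\lambda\mapsto\rho+\lambda$ takes compact subsets of $ML(\Sigma(\rho))$ to compact subsets of $Curr(F)-\{0\}$, so $\theta$ is a Radon measure. It is nonzero and $\Stab(\rho)$-invariant. It is ergodic, because a $\Stab(\rho)$-invariant subset of $Z_\rho$ is the intersection of $Z_\rho$ with the union of its $Out(F)$-translates. Hence $(\rho,\theta)$ is admissible and $m=m_{\rho,\theta}$.
\end{proof}

For a connected orientable surface $S$, the Thurston measure is $Mod(S)$-ergodic~\cite{Mas}. Its multiples are the only $Mod(S)$-invariant Radon measures on $ML(S)$ that are concentrated on $ML_0(S)-\{0\}$. This is part of the classification in~\cite{LM}; for the one-holed torus and the four-holed sphere it goes back to~\cite{Da}. For a set $J$ of components of an orientable surface, let $\theta_J$ be the product of their Thurston measures with the unit masses at $0$ on the other components.

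\begin{cor}\label{cor:orient}
Let $\rho$ be discrete and let $\Sigma(\rho)$ be orientable. Then $(\rho,\theta)$ is admissible if and only if $\theta=c\sum_{J\in\mathcal O}\theta_J$, where $c>0$ and $\mathcal O$ is a $\Stab(\rho)$-orbit of sets of components of $\Sigma(\rho)$. For $\mathcal O=\{\varnothing\}$ the measure $m_{\rho,\theta}$ is a multiple of the counting measure on the orbit of $\rho$.
\end{cor}

\begin{proof}
Let $(\rho,\theta)$ be admissible. Let $\theta'$ be the restriction of $\theta$ to the laminations that are nonzero exactly on the components in $J$. Take $S\in J$ and a relatively compact Borel set $K$ of laminations on the remaining components. The measure $E\mapsto\theta'(E\times K)$ on $ML(S)$ is Radon, $Mod(S)$-invariant and concentrated on $ML_0(S)-\{0\}$. So it is a multiple of the Thurston measure. Thus $\theta'$ is the product of that measure with an invariant measure on the remaining components, and by induction $\theta'=c_J\theta_J$.

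Each $\theta_J$ is ergodic under the product group $Mod(\Sigma(\rho))$, and $\Stab(\rho)$ permutes these measures. So $\sum c_J\theta_J$ is invariant and ergodic exactly when it has the stated form.
\end{proof}

Let $\mathcal M\subseteq Curr(F)$ be the closure of the set of multiples of counting currents of primitive elements. Its projectivization is the unique minimal set for $Out(F)$ in the space of projectivized currents~\cite{KL07}.

\begin{cor}\label{cor:nothurston}
Let $k\ge3$ and let $m$ be a nonzero invariant Radon measure.
\begin{enumerate}
\item There is $c>0$ with $m(\{1\le\|\mu\|\le R\})\ge e^{cR}$ for all large $R$. In particular, $m$ is not homogeneous of any degree.
\item If $m$ is ergodic, then it is singular with respect to its image under $\mu\mapsto t\mu$ for every positive $t\ne1$.
\item For $m$-almost every $\mu\in\mathcal M$ there is a nontrivial free splitting of $F$ whose vertex groups carry $\mu$.
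\end{enumerate}
\end{cor}

\begin{proof}
Countably many sets $Y(\{a\},L,\varepsilon)$ with $a\in A$ and $L\ge1$ cover the nonzero currents. One of them has positive measure. For these $L$ and $\varepsilon$ the number $M$ grows linearly in $N$, so Proposition~\ref{prop:cusp} gives (1).

The function $\inf_\phi\|\phi\mu\|$ is invariant and homogeneous of degree one. It is positive on each $Z_\rho$, because $\rho$ is discrete. For ergodic $m$ it is therefore almost everywhere equal to a positive constant, which gives (2).

The $2$-connected currents on $F$ form an open set. By Corollary~\ref{cor:sys}(2) this set contains no weighted primitive class, so it is disjoint from $\mathcal M$. The factors of a tame current in $\mathcal M$ are therefore proper free factors, and (3) follows from Theorem~\ref{thm:tame}.
\end{proof}

\begin{rem}
The assumption $k\ge3$ is necessary. The Thurston measure of the one-holed torus is an ergodic $Out(F_2)$-invariant Radon measure on $Curr(F_2)$. It is homogeneous, and by (S2) the orbit of almost every current accumulates at $0$. So Theorems~\ref{thm:tame} and~\ref{thm:main} both fail in rank two.
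\end{rem}

\end{document}
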